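\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[round]{natbib}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\RR}{\mathcal{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ph}{\mathrm{ph}}
\newcommand{\bit}{\mathrm{bit}}
\newcommand{\Dec}{\mathrm{Dec}}

\begin{document}

\title{Computational Boundaries for Hidden Clique and Submatrix Localization from Circular Ring-LWE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Computational lower bounds for submatrix localization, like many others in high-dimensional statistics, rest on the hidden clique hypothesis. To our knowledge, no nontrivial case of that hypothesis has been derived from a standard cryptographic assumption. We give such a derivation. The assumption is the subexponential circular security of ring learning with errors, the type of assumption on which fully homomorphic encryption is built.

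Under it, a clique of size $\log^{2-\delta} n$ planted in $G(n,1/2)$ cannot be detected or found in polynomial time. For cliques of size $K\log n$ the required time is $\exp(\log^{2-o(1)} n)$, which matches exhaustive search. Finding a maximum clique of $G(n,1/2)$, with nothing planted, is equally hard. For a submatrix with sides between $\log^2 n$ and $n^{1/2-\epsilon}$ in independent Gaussian noise, efficient localization needs a signal to noise ratio $\log^{1/2-o(1)} n$ times the statistical boundary. The reduction lets each row guess the secret key modulo a prime ideal and each column guess the noise of a ciphertext. It does not reach cliques of polynomial size.
\end{abstract}

\section{Introduction}

Many problems in high-dimensional inference ask for a small structured signal $M$ in an observation
\begin{equation}\label{eq:model}
X=M+Z
\end{equation}
with independent noise entries. Exhaustive search often succeeds at signal levels where all known efficient methods fail. The usual way to show that such a gap is real is a reduction from the hidden clique problem. \citet{ma2015} took this route for submatrix detection, and \citet{cai2017} took it for submatrix localization.

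This explanation has a weakness. A hidden clique is itself a hidden submatrix, so the argument assumes one instance of the phenomenon it sets out to explain. One would like to derive the gap from a problem that is believed to be hard for unrelated reasons. This paper does so, starting from a central assumption of lattice cryptography.

\subsection{Problem Formulation}

In the \emph{submatrix model}, $X$ is an $n\times n$ matrix of the form \eqref{eq:model} with $M=\lambda\cdot 1_{R}1_{C}^T$ and i.i.d.\ noise $Z_{ij}\sim\mathcal N(0,\sigma^2)$. The sets $R,C\subset[n]$ are independent and uniform, of sizes $k_m\le k_n$. The null model is $M=0$.

In the \emph{hidden clique model} $\mathcal G(n,\kappa)$, a uniform set $R$ of $\kappa$ vertices of the random graph $G(n,1/2)$ is made into a clique. The null model is $G(n,1/2)$.

In both models, \emph{localization} asks for the planted set. Our lower bounds apply even when only $R$ is requested. \emph{Detection} asks for a test between the planted and null models. The \emph{advantage} of a test is the absolute difference of its two acceptance probabilities.

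The statistical boundaries are known. Exhaustive search localizes the submatrix once $\lambda/\sigma$ is a large enough multiple of
$$
{\sf SNR_s}=\sqrt{\frac{\log n}{k_m}}
$$
\citep{butucea2015,cai2017}. It finds a hidden clique of size at least $(2+\epsilon)\log_2 n$, and can be made to run in time $\exp(O(\log^2 n))$. The question is whether efficient algorithms can come close to these boundaries.

\subsection{Prior Work}

\citet{karp1976} asked how large a clique can be found efficiently in $G(n,1/2)$. The largest has size about $2\log_2 n$, and polynomial time algorithms reach only about half of that; see \citet{le2026} for the current state. The planted version is due to \citet{jerrum1992} and \citet{kucera1995}. Known efficient algorithms need $\kappa$ of order $\sqrt n$ \citep[see][]{kunisky2026}.

The evidence for hardness has been of two kinds. The first consists of lower bounds for restricted methods, such as the Metropolis process \citep{jerrum1992}, sum-of-squares relaxations \citep{barak2019} and low-degree polynomials \citep{sohn2025}. The second consists of reductions among planted problems \citep{ma2015,cai2017,brennan2018,bresler2023}. In particular, \citet{hirahara2024} proved many forms of the hidden clique hypothesis equivalent, including a worst-case form on incompressible graphs. Counting cliques in a random graph is known to be hard under worst-case assumptions \citep{boix2019}, but that result does not extend to detecting or finding them. In cryptography, hidden clique has served as an assumption \citep{juels2000,ghosal2025}.

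Lattice assumptions have given lower bounds for other statistical problems. Examples are learning Gaussian mixtures \citep{bruna2021,gupte2022} and the symmetric perceptron \citep{vafa2025}. We know of no earlier reduction from lattice problems, or from any other standard cryptographic assumption, to hidden clique at a statistically detectable size.

Our tools come from homomorphic encryption. Ring-LWE is due to \citet{lpr2013}, and computing with an encrypted secret key is due to \citet{gentry2009}. We use the ciphertexts of \citet{gsw2013}, the Chinese remainder slots of \citet{smart2014}, the sanitization of \citet{ducas2016}, and the passage from a ring to a module over a subring \citep[see][]{peikert2019}. Circular homomorphic encryption was used inside a security proof by \citet{canetti2019}. Letting vertices stand for guesses goes back to \citet{fglss1996}. Our choice of plaintext is the likelihood encoder of \citet{song2016}.

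\subsection{Notation}

Logarithms are natural unless a base is shown. For an integer polynomial $u$, $\|u\|$ is the largest absolute value of a coefficient. Residues modulo an integer are represented by their smallest absolute values, and $\lfloor\cdot\rceil$ rounds each coefficient to a nearest integer. For densities $f,g$ we write $H^2(f,g)=\int(\sqrt f-\sqrt g)^2$ and $\chi^2(g\|f)=\int (g-f)^2/f$. Two laws are \emph{within} $\Delta$ if their total variation distance is at most $\Delta$. That distance is at most $H$.

Algorithms are classical and randomized. Model parameters are computable in time $\poly(n)$. All inequalities are asserted for sufficiently large $n$ and $d$.

\subsection{Our Contributions}

The circular Ring-LWE hypothesis $\sf CRLWE$ is stated in Section~\ref{sec:hyp}. It says that a Ring-LWE secret key remains about as hard to find as lattice reduction suggests, even when encryptions of its own bits are published.

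\begin{theorem}[Computational Boundaries from Circular Ring-LWE]\label{thm:main}
Assume $\sf CRLWE$. Fix $\alpha\ge0$ and $\delta>0$ with $\alpha+\delta<1$, and fix $0<\epsilon<1/2$. Let $\A$ be any algorithm with running time at most
$$
\exp\big(\log^{2-\alpha-\delta}n\big),
$$
for example any polynomial time algorithm.
\begin{enumerate}
\item[(i)] \emph{Hidden clique.} If $\log n\le\kappa\le\log^{1+\alpha}n$, then the advantage of $\A$ in testing $\mathcal G(n,\kappa)$ against $G(n,1/2)$ tends to $0$. So does the probability that $\A$ finds the planted clique.
\item[(ii)] \emph{Submatrix localization.} If $\log n\le k_m\le k_n\le n^{1/2-\epsilon}$ and
$$
\frac\lambda\sigma\le \min\Big\{1,\ {\sf SNR_s}\cdot\log^{\alpha/2}n\Big\},
$$
then $\PP(\A(X)=R)\to0$. The detection advantage of $\A$ also tends to $0$.
\item[(iii)] \emph{Maximum clique.} The probability that $\A$ finds a clique of size at least $2\log_2n-\log^{1-\delta}n$ in $G(n,1/2)$ tends to $0$.
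\end{enumerate}
\end{theorem}

Part (i) proves the hidden clique hypothesis for all sizes up to $\log^{2-\delta}n$. With $\alpha=0$ it shows that the exponent $2$ in the running time $\exp(O(\log^2n))$ cannot be lowered. Part (ii) separates the computational and statistical boundaries by an unbounded factor, with independent Gaussian noise and with no planted problem assumed hard. For $k_m\le\log^{1+\alpha}n$ it gives hardness for all $\lambda/\sigma\le1$, the level that \citet{cai2017} obtain in the sparse regime from the hidden clique hypothesis. Part (iii) gives a conditional negative answer to Karp's question for cliques of nearly maximum size.

The theorem falls short of the full hidden clique hypothesis, which allows $\kappa$ up to $n^{1/2-\epsilon}$. Section~\ref{sec:dis} explains where the method stops.

\subsection{Organization of the Paper}

Section~\ref{sec:comp} states the hypothesis and describes the reduction. Section~\ref{sec:dis} discusses its limits, and Section~\ref{sec:pf} contains the proofs. Appendix~\ref{app} proves the one fact we need about homomorphic encryption.

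\section{Computational Boundary}\label{sec:comp}

\subsection{Algorithmic Reduction and Computational Lower Bound}\label{sec:hyp}

Let $d$ be a power of $4$, let $\RR=\Z[\xi]/(\xi^d+1)$, and write $\RR_q=\RR/q\RR$. The modulus $q$ is any integer with
\begin{equation}\label{eq:q}
d^{80}\le q\le\exp(\sqrt d).
\end{equation}
Let $\mathcal D$ be a law on $\{e\in\RR:\|e\|\le d^2\}$, for instance with independent truncated discrete Gaussian coefficients of width $d$. The \emph{secret} is $s\sim\mathcal D$. A \emph{sample} is a row vector $(a,as+e)\in\RR_q^2$, with $a$ uniform and $e\sim\mathcal D$ drawn afresh.

Add $d^2$ to each coefficient of $s$ and list the binary digits of the results as $z=(z_1,\dots,z_{d'})$, where $d'\le3d\log_2d$. Put $\ell=\lceil\log_2q\rceil\le2\sqrt d$. Let $G$ be the $2\ell\times2$ matrix with rows $(2^i,0)$ and $(0,2^i)$, $0\le i<\ell$. The \emph{public key} consists of $2d\ell$ samples $(a_i,b_i)$ and the matrices
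$$
K_t=Z_t+z_tG,\qquad 1\le t\le d',
$$
where the rows of each $Z_t$ are further samples. Thus $K_t$ is the encryption of the key bit $z_t$ in the ring form of the scheme of \citet{gsw2013}.

\paragraph{Circular Ring-LWE Hypothesis ($\sf CRLWE$)}
For every $0<\gamma<1/2$ there are moduli $q(d)$ with $d^\gamma\le\log q\le2d^\gamma$, and laws $\mathcal D_d$, with the following property. For no $\delta'>0$ does an algorithm running in time $\exp(d^{1-\gamma-\delta'})$ recover $s$ from the public key with probability at least $1/2$ for infinitely many $d$.

\medskip
Publishing the encrypted key bits is the standard way to obtain fully homomorphic encryption; see \citet{mv2024} for a survey of such assumptions. The best attacks we know ignore the circularity and apply lattice reduction \citep{schnorr1987}, in time $\exp(d^{1+o(1)}/\log q)$. The hypothesis says that the exponent of $d$ here is right. It asks only that the key be hard to find.

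Call a public key \emph{regular} if the sum of a uniformly random subset of $a_1,\dots,a_{2d\ell}$ is within $1/8$ of uniform on $\RR_q$. Almost all keys are regular (Lemma~\ref{lma:regular}). The next theorem is unconditional. To treat both models together, set
$$
I=(\lambda/\sigma)^2\ \text{ in the submatrix model},\qquad I=\log 2,\ \ k_m=k_n=\kappa\ \text{ in the clique model}.
$$

\begin{theorem}[Reduction from Key Recovery]\label{thm:red}
Fix $0<\epsilon<1/2$. Let $d=d(n)$ be the largest power of $4$ with $d^{60\sqrt d}\le n^\epsilon$, so that $\log n=\Theta(\sqrt d\log d)$. Suppose that \eqref{eq:q} holds and that
\begin{equation}\label{eq:cond}
\log n\le k_m\le k_n\le n^{1/2-\epsilon},\qquad I\le1,\qquad k_mI\le\frac{\sqrt d\,\log q}{64}.
\end{equation}
Let $\A$ be an algorithm for the corresponding model. For every regular public key the following hold.
\begin{enumerate}
\item[(a)] If $\A$ has detection advantage at least $n^{-\epsilon/5}$, or outputs $R$ with probability at least $n^{-\epsilon/5}$, then $s$ can be found with probability at least $0.9$ using $\poly(n)$ time and calls to $\A$.
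\item[(b)] In the clique model, if $\A$ outputs $R$ with probability at least $\tau\ge2^{-d^2}$, then $\poly(n)/\tau^2$ time and calls suffice.
\end{enumerate}
\end{theorem}

A weaker hypothesis, with polynomial modulus, already rules out every constant multiple of the statistical boundary.

\begin{corollary}[Polynomial Modulus]\label{cor:poly}
For every $K\geq 1$ and $0<\epsilon<1/2$ there is $A$ with the following property. Suppose that for some moduli $d^A\le q\le\poly(d)$, some laws $\mathcal D_d$ and some $\delta'>0$, key recovery is impossible, in the above sense, in time $\exp(d^{1/2+\delta'})$. Then the conclusions of Theorem~\ref{thm:main}(i) and (ii) hold for all polynomial time algorithms, with the upper bounds on $\kappa$ and $\lambda/\sigma$ replaced by $K\log n$ and $\min\{1,K\cdot{\sf SNR_s}\}$.
\end{corollary}

The idea of the reduction can be seen by counting bits. Among $n$ random binary columns, one can expect a column with prescribed values on $\log_2n$ given rows, and no more. We use encryption to prescribe many more values at the same cost.

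Each row guesses the secret modulo one prime ideal, which takes $O(\sqrt d\log d)$ bits. Each column is a ciphertext together with a guess of its noise, which also takes $O(\sqrt d\log d)$ bits. So each guess is right with probability a small inverse power of $n$. When both are right, the row decrypts its own part of the plaintext. The whole plaintext has order $\sqrt d\log q$ bits, far more than $\log n$. Homomorphic evaluation lets us choose these bits to suit the correct rows, without knowing which rows are correct.

\subsection{Decryption One Slot at a Time}

Put $r=\sqrt d$ and $\RR'=\Z[\xi^r]\subset\RR$. Then $\RR'\cong\Z[\omega]/(\omega^r+1)$ with $\omega=\xi^r$. The secret can be written uniquely as $s=\sum_{i=0}^{r-1}\xi^is_i$ with $s_i\in\RR'$.

Let $T=\lfloor\log q/(16\log d)\rfloor$, so that $5\le T\le r$. By Lemma~\ref{lma:primes} we can fix $T$ distinct primes in $(2d^2,d^{16}]$, all congruent to $1$ modulo $2r$. Their product $Q$ satisfies $d^{10}<Q\le q$. Modulo each of these primes, $\omega^r+1$ has $r$ distinct roots.

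A \emph{slot} is a pair of such a prime and such a root. Number the slots $(p_j,\zeta_j)$, $1\le j\le W$, so that the first $r$ share one prime. Their number $W=rT$ satisfies
\begin{equation}\label{eq:W}
\frac{\sqrt d\,\log q}{32\log d}\le W\le d .
\end{equation}
For $y\in\RR'$ write $y[j]=y(\zeta_j)\in\F_{p_j}$. By the Chinese remainder theorem, $y\mapsto(y[j])_j$ identifies $\RR'_Q=\RR'/Q\RR'$ with $\prod_j\F_{p_j}$.

\begin{lemma}[Guarantee for Encrypted Evaluation]\label{lma:eval}
For every regular public key there are laws $\mathcal E_\mu$, $\mu\in\RR'_Q$, on tuples $c=(h_0,\dots,h_{r-1},y)$ of elements of $\RR'_Q$, with the following properties.
\begin{enumerate}
\item[(a)] Under $\mathcal E_\mu$,
$$
y=\sum_{i}h_is_i+\mu+e \pmod Q,
$$
where $e\in\RR'$, $\|e\|\le2d^8$, and $\PP(e=0)=p_*:=(2d^8+1)^{-r}\ge d^{-9r}$.
\item[(b)] Given the public key and a Boolean circuit $F:\{0,1\}^{d'}\to\RR'_Q$, one can sample a law within $2^{-3d^2}$ of $\mathcal E_{F(z)}$, in time polynomial in $q$ and the size of $F$.
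\end{enumerate}
\end{lemma}

We call $c$ a ciphertext, with plaintext $\mu$ and noise $e$. Since $Q>d^{10}$, the noise can be computed from $c$, $\mu$ and $s$. Note that $\mathcal E_{F(z)}$ depends on the circuit only through its value. The lemma combines known techniques and is proved in Appendix~\ref{app}.

A \emph{label} is a pair $(j,x)$ with $j\in[W]$ and $x\in\F_{p_j}^r$. There are $N_0\le d^{17r}$ labels. The \emph{correct} label of slot $j$ is the one with $x_i=s_i[j]$ for all $i$. Anyone can compute
$$
\Dec(c;j,x)=y[j]-\sum_ih_i[j]\,x_i .
$$
For a correct label, this equals $\mu[j]+e[j]$. The correct labels of the first $r$ slots determine $s$ modulo $p_1>2d^2$, and hence determine $s$.

\subsection{Generating a Single Column}

Rescale so that $\sigma=1$. Let $(P_0,P_1)$ be $(\mathcal N(0,1),\mathcal N(\lambda,1))$ in the submatrix model and $(\mathrm{Bern}(1/2),\mathrm{Bern}(1))$ in the clique model. In both cases the likelihood ratio $L=dP_1/dP_0$ satisfies $\E_{P_0}L^2=\exp(I)$. Fix a parameter $0<\eta\le1/6$ and put $\rho=\eta p_*$.

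\medskip
\begin{algorithm}[H]
\KwIn{The public key. A finite set $U$ of rows with labels $(j_u,x_u)$. A circuit that computes from $z$ a set $S\subseteq U$ of correctly labelled rows, and declares the column \emph{open} or \emph{closed}.}
\KwOut{A column $(X_u)_{u\in U}$ and a ciphertext $c$.}
1. For each $u\in U$ draw a table $(\phi_u(w):w\in\F_{p_{j_u}})$. All entries are independent with law $P_0$\;
2. Build a circuit $F$, with the tables and fresh coins hard-wired, that acts on $z$ as follows. It forms $S_j=\{u\in S:j_u=j\}$ and
$$
L_j(w)=\prod_{u\in S_j}L(\phi_u(w)),\qquad \bar L_j=\frac1{p_j}\sum_{w\in\F_{p_j}}L_j(w),\qquad \bar L=\prod_{j=1}^W\bar L_j .
$$
It makes an open column \emph{active} with probability $\min\{1,\eta\bar L\}$. A closed column is never active. For an active column it draws the $\mu[j]$ independently, with $\PP(\mu[j]=w)$ proportional to $L_j(w)$. Otherwise it sets $\mu=0$. It outputs $\mu$\;
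3. Obtain $c$ from Lemma~\ref{lma:eval}(b), and set $X_u=\phi_u(\Dec(c;j_u,x_u))$ for $u\in U$.
\caption{Column Generation}\label{alg:col}
\end{algorithm}
\medskip

Let $J=1$ if the column is active and $c$ has noise $e=0$, and let $J=0$ otherwise. The reduction does not learn $J$. However, a later circuit can compute $J$ from $z$ and the recorded tables, coins and ciphertext.

We say that Algorithm~\ref{alg:col} is run \emph{exactly} if Step 2 uses exact arithmetic and $c$ is drawn from $\mathcal E_\mu$. The \emph{target law} of $(J,X)$ is defined as follows. The flag $J$ is $\mathrm{Bern}(\rho)$ for an open column and $0$ for a closed one. Given $J$, the entries are independent, with $X_u\sim P_1$ if $J=1$ and $u\in S$, and $X_u\sim P_0$ otherwise.

\begin{lemma}[Guarantee for Column Generation]\label{lma:col}
Suppose that $|S_j|\,I\le\log d$ for every slot $j$. Let $f$ be the law of $(J,X)$ when Algorithm~\ref{alg:col} is run exactly, and let $g$ be the target law. Then
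$$
H^2(f,g)\le\eta^2d^{10r}.
$$
In the clique model, also $\chi^2(g\|f)\le\eta^2d^{10r}$.
\end{lemma}

The danger is an active column with nonzero noise. It carries signal in the slots where $e$ vanishes, and such columns far outnumber those with $J=1$. But a small nonzero algebraic integer lies in few prime ideals. Each such column therefore carries little signal, and the inactive columns hide it.

\subsection{Extension to Matrices and Graphs}

We now generate the columns one after another, reading slot numbers modulo $W$. Put $z_0=1$, and take
\begin{equation}\label{eq:rho}
\rho=n^{-(1+\epsilon)/2},\qquad \eta=\rho/p_* .
\end{equation}

\begin{algorithm}[H]
\KwIn{The public key and an index $t\in\{0,1,\dots,d'\}$.}
\KwOut{An $n\times n$ matrix, or a graph on $n$ vertices.}
1. Label the rows (or vertices) $1,\dots,n$ by cycling through all $N_0$ labels\;
2. For $v=1,\dots,n$ run Algorithm~\ref{alg:col} with the following inputs, and call its flag $J_v$.

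\quad\emph{Submatrix model.} Take $U=[n]$. Form $S$ by choosing, for $i=1,\dots,k_m$, the first unused row with the correct label of slot $i$. The column is open if $z_t=1$ and $\sum_{u<v}J_u<k_n$. The output is column $v$ of the matrix.

\quad\emph{Clique model.} Take $U=[v-1]$ and $S=\{u<v:J_u=1\}$. The column is open if $z_t=1$, $|S|<\kappa$, and $v$ has the correct label of slot $|S|+1$. The output gives the edges between $v$ and $U$\;
3. Permute the rows and the columns independently and uniformly (or permute the vertices uniformly).
\caption{Reduction to the Planted Models}\label{alg:red}
\end{algorithm}
\medskip

The circuit for step $v$ recomputes all earlier plaintexts and flags from $z$ and the record, so it has size $\poly(n)$. Since $q\le n$, the algorithm runs in time $\poly(n)$. Its \emph{planted sets} are the images under Step 3 of $S$ and $\{v:J_v=1\}$ in the submatrix model, and of $\{v:J_v=1\}$ in the clique model.

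\begin{lemma}[Guarantee for the Reduction]\label{lma:red}
In the setting of Theorem~\ref{thm:red}, fix a regular public key.
\begin{enumerate}
\item[(a)] If $z_t=0$, the output of Algorithm~\ref{alg:red} is within $1/n$ of the null model.
\item[(b)] If $z_t=1$, the output together with its planted sets is within $2n^{-\epsilon/4}$ of the planted model.
\item[(c)] Let $z_t=1$ in the clique model. Consider an event determined by the graph, the planted set and independent coins. If it has probability at least $\tau\ge2^{-d^2}$ under $\mathcal G(n,\kappa)$, then it has probability at least $\tau^2/16$ under Algorithm~\ref{alg:red}.
\end{enumerate}
\end{lemma}

Thus a detection algorithm reads the bits of the key, and a localization algorithm points to the correct labels.

\section{Discussion}\label{sec:dis}

\paragraph{Larger Cliques}
The planted part of a column carries order $\sqrt d\log q$ bits, and $\log n$ is of order $\sqrt d\log d$. Once $\log q$ reaches $\sqrt d$, up to logarithmic factors, lattice reduction finds the key in time $\poly(n)$. This is why the method stops at $\kappa\approx\log^2n$. Cliques of polynomial size remain out of reach, as does the dense regime $k_n\gg\sqrt n$. The reduction uses the ring only through the number of labels, Lemma~\ref{lma:eval} and Lemma~\ref{lma:zeros}. An encryption scheme with these properties and a longer plaintext would give larger cliques.

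\paragraph{The Role of Circularity}
The plaintext depends on the planted rows, and these are defined by the key. The reduction therefore needs encryptions of functions of the key. Without the matrices $K_t$, and for suitable $q$ and $\mathcal D$, key recovery is as hard as worst-case problems on ideal lattices under quantum reductions \citep{lpr2013}. We do not know such a result for the circular problem. One with the corresponding running times would, by Theorem~\ref{thm:red}, give a worst-case basis for hidden clique.

\paragraph{Karp's Problem}
Our proof of Theorem~\ref{thm:main}(iii) loses a factor polynomial in the expected number of cliques of the target size. At size $(1+\epsilon)\log_2n$ this loss exceeds the cost of attacking the key directly. The question at that size stays open.

\section{Proofs}\label{sec:pf}

\subsection{Prerequisite Lemmas}

We use Linnik's theorem in the form given by \citet{xylouris2011}: there is an absolute constant $C$ such that every residue class coprime to a modulus $D$ contains a prime of size at most $CD^{5.2}$.

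\begin{lemma}[Choice of Primes]\label{lma:primes}
There are at least $r$ primes $p\equiv1\pmod{2r}$ in $(2d^2,d^{16}]$, and they can be found in time $\poly(d)$.
\end{lemma}

\begin{proof}
The numbers $2d^2+1+2ri$, $0\le i<r$, are odd and lie in $(2d^2,d^3)$. They give distinct classes coprime to $D=d^3$, which is a power of $2$ divisible by $2r$. Each class contains a prime of size at most $Cd^{15.6}\le d^{16}$. These primes have the stated properties, and trial division finds them.
\end{proof}

\begin{lemma}[Regular Keys]\label{lma:regular}
A public key is regular with probability at least $1-16q^{-d}$. For a regular key, $s$ is the only $s'\in\RR$ with $\|s'\|\le d^2$ and $\|b_i-a_is'\|\le d^2$ for all $i$. In particular, a candidate secret can be checked efficiently.
\end{lemma}

\begin{proof}
The first claim is the leftover hash argument. For two distinct subsets, the difference of their sums is uniform on $\RR_q$. So the expected $\chi^2$-divergence of a random subset sum from uniform is at most $q^d2^{-2d\ell}\le q^{-d}$. Total variation is at most $\frac12\sqrt{\chi^2}$, and Markov's inequality gives the claim.

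Suppose that $s'\ne s$ satisfies the conditions, and put $\Delta=s-s'$. Then $\Delta\neq0$ in $\RR_q$, and every subset sum $u$ has $\|u\Delta\|\le4d^3\ell<q/4$. For uniform $u$, the constant coefficient of $u\Delta$ is uniform on a nonzero subgroup of $\Z_q$. Its absolute value is then below $q/4$ with probability at most $2/3$. This contradicts regularity.
\end{proof}

\begin{lemma}[Small Elements Vanish in Few Slots]\label{lma:zeros}
Let $e\in\RR'$ be nonzero with $\|e\|\le2d^8$, and let $V(e)=\{j:e[j]=0\}$. Then $\prod_{j\in V(e)}p_j\le d^{9r}$.
\end{lemma}

\begin{proof}
Since $r$ is a power of $2$, the polynomial $\omega^r+1$ is irreducible and $\RR'$ is a domain. Multiplication by $e$ is thus a nonsingular $r\times r$ integer matrix, with entries at most $\|e\|$ in absolute value. By Hadamard's inequality, $|\RR'/e\RR'|\le(\sqrt r\,\|e\|)^r\le d^{9r}$. The map $\RR'\to\prod_{j\in V(e)}\F_{p_j}$ is onto and vanishes on $e\RR'$. The claim follows.
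\end{proof}

\begin{lemma}[Chain Rule]\label{lma:chain}
Let $f,g$ be laws of a sequence of $n$ steps, with conditional laws $f^{(v)},g^{(v)}$ at step $v$, and let $h\le1$. If $H^2(f^{(v)},g^{(v)})\le h$ for all steps and histories, then $H^2(f,g)\le nh$. If $\chi^2(g^{(v)}\|f^{(v)})\le h$ for all steps and histories, then $\int g^2/f\le(1+h)^n$.
\end{lemma}

\begin{proof}
The hypotheses say that $\int\sqrt{f^{(v)}g^{(v)}}\ge1-h/2$ and $\int (g^{(v)})^2/f^{(v)}\le1+h$. Integrate out the steps from last to first. This gives $\int\sqrt{fg}\ge(1-h/2)^n\ge1-nh/2$ in the first case and the stated bound in the second.
\end{proof}

\subsection{Main Proofs}

\begin{proof}[Proof of Lemma~\ref{lma:col}]
For a closed column, $c\sim\mathcal E_0$ is independent of the tables. Then $X\sim P_0^{U}$ and $J=0$, so $f=g$.

Now let the column be open. Let $f_i$ and $g_i$ be the densities of $X$ on the event $\{J=i\}$, with respect to $P_0^U$. Integrals below are against this measure. Put $\Lambda_j(X)=\prod_{u\in S_j}L(X_u)$. Under $P_0^U$ the $\Lambda_j$ are independent, with mean $1$ and second moment $\exp(|S_j|I)\le d$. The target law is
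$$
g_0=1-\rho,\qquad g_1=\rho\prod_j\Lambda_j .
$$

\emph{Step 1: the tables of an active column.} Given the tables, the probability that the column is active with plaintext $\mu$ is $0$ if $\bar L=0$. Otherwise it is
\begin{equation}\label{eq:tilt}
\min\{1,\eta\bar L\}\prod_j\frac{L_j(\mu[j])}{p_j\bar L_j}\ \le\ \eta\prod_j\frac{L_j(\mu[j])}{p_j}.
\end{equation}
Define a law $\nu$ of $(\mu,\phi)$ as follows. The plaintext $\mu$ is uniform. Given $\mu$, the table entries are independent. The entries $\phi_u(\mu[j_u])$ with $u\in S$ have law $P_1$, and all others have law $P_0$. By \eqref{eq:tilt}, the law of $(\mu,\phi)$ restricted to the active event is dominated by $\eta\nu$.

The $\bar L_j$ are independent with mean $1$, and $\E\bar L_j^2\le1+d/p_j\le1+1/d$. Since $W\le d$, we get $\E\bar L^2\le3$. Using $(x-1)_+\le x^2/4$, the mass lost in the domination is
\begin{equation}\label{eq:loss}
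\eta-\E\min\{1,\eta\bar L\}=\E(\eta\bar L-1)_+\le\eta^2 .
\end{equation}

\emph{Step 2: the entries of an active column.} Draw $(\mu,\phi)\sim\nu$ and then $c\sim\mathcal E_\mu$. Given $\mu$, the ciphertext is independent of the tables. A row $u\in S_j$ reads its table at $\mu[j]+e[j]$. Hence, given $(\mu,c)$, the entries $X_u$ are independent. They have law $P_1$ when $u\in S_j$ with $j\in V(e)$, and law $P_0$ otherwise. The conditional density of $X$ is therefore $\prod_{j\in V(e)}\Lambda_j$.

For every $\mu$, the event $e=0$ has probability $p_*$. With Step 1 this gives
\begin{equation}\label{eq:f1}
0\le f_1\le g_1,\qquad\int(g_1-f_1)\le p_*\eta^2=\rho\eta .
\end{equation}
Active columns with $e\ne0$ contribute at most $\eta B_1$ to $f_0$, where
$$
B_1=\E_e\Big[1_{\{e\ne0\}}\prod_{j\in V(e)}\Lambda_j\Big]
$$
and $e$ has its law in the experiment just described. By Jensen's inequality and Lemma~\ref{lma:zeros},
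$$
\int B_1^2\le\E_e\big[1_{\{e\ne0\}}\,d^{|V(e)|}\big]\le d^{9r}.
$$

\emph{Step 3: an inactive column.} Draw $c^0\sim\mathcal E_0$ in advance, independently of everything else, and use it if the column is inactive. Let $X^0\sim P_0^U$ be the column read with $c^0$. The inactive event contributes $\PP(\text{inactive}\mid X^0)$ to $f_0$.

All rows of $S_j$ read the same position. Thus, given $(c^0,X^0)$, one term of $\bar L_j$ equals $\Lambda_j(X^0)$ and the other terms have mean $1$. Different slots remain independent. So $\E[\bar L\mid X^0]=B_2(X^0)$, where
$$
B_2=\prod_j\Big(1+\frac{\Lambda_j-1}{p_j}\Big),\qquad \int B_2^2\le\prod_j\Big(1+\frac d{p_j^2}\Big)\le2 .
$$
The contribution of the inactive event lies between $1-\eta B_2$ and $1$.

\emph{Step 4: conclusion.} We have shown that $1-\eta B_2\le f_0\le1+\eta B_1$. Since $\rho\le\eta$, it follows that $|f_0-g_0|\le\eta(1+B_1+B_2)$, and so
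\begin{equation}\label{eq:f0}
\int(f_0-g_0)^2\le3\eta^2(3+d^{9r})\le4\eta^2d^{9r}.
\end{equation}
By \eqref{eq:f1} and \eqref{eq:f0},
$$
H^2(f,g)\le\int(g_1-f_1)+\int\frac{(f_0-g_0)^2}{g_0}\le\eta^2+8\eta^2d^{9r}\le\eta^2d^{10r}.
$$

In the clique model, $\Lambda_j\le2^{|S_j|}\le d$. Hence $B_2\le(1+1/d)^d\le3$ and $f_0\ge1/2$. On $\{J=1\}$ the entries in $S$ all equal $1$. The other entries are uniform, because their tables are independent of $(J,c)$. So $f_1$ is a constant multiple of $g_1$, and by \eqref{eq:f1} the constant lies in $[1-\eta,1]$. Therefore
$$
\chi^2(g\|f)\le\frac{\rho\eta^2}{1-\eta}+8\eta^2d^{9r}\le\eta^2d^{10r}. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lma:red}]
We compare three processes. The \emph{actual} process is Algorithm~\ref{alg:red}. In the \emph{exact} process, every call to Algorithm~\ref{alg:col} is run exactly. In the \emph{target} process, every pair $(J_v,X_{\cdot v})$ is drawn from its target law.

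\emph{Actual versus exact.} Let the circuits read the table entries to $n$ binary places and compute the sampling probabilities to the same accuracy. Gaussian entries exceed $n$ in absolute value with probability at most $2\exp(-n^2/2)$, and in the Gaussian case $\log L$ is affine with slope at most $1$. So rounding costs at most $\poly(n)2^{-n}$ in total variation. Given the past and the current tables and coins, the circuit is fixed, and Lemma~\ref{lma:eval}(b) applies. Since $d^3\le n\le2^d$, the two processes are within
\begin{equation}\label{eq:negl}
n2^{-3d^2}+\poly(n)2^{-n}\le2^{-2d^2}/16 .
\end{equation}
If $z_t=0$, all columns are closed and the exact process gives the null model. This proves (a). From now on let $z_t=1$.

\emph{Exact versus target.} The rows of $S$ have correct labels and use the slots cyclically. By \eqref{eq:cond} and \eqref{eq:W},
$$
|S_j|\,I\le\frac{k_mI}{W}+I\le\tfrac12\log d+1\le\log d .
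$$
Also $\eta\le\rho d^{9r}\le n^{-1/2}$. So Lemma~\ref{lma:col} applies at every step. By \eqref{eq:rho} and $d^{60r}\le n^\epsilon$, its bound is
$$
h=\eta^2d^{10r}\le n^{-1-\epsilon}d^{28r}\le n^{-1-\epsilon/2}.
$$
The secret and the public key are fixed. In the exact process, the law of $(J_v,X_{\cdot v})$ given the whole past then depends only on $J_1,\dots,J_{v-1}$. We may therefore apply Lemma~\ref{lma:chain} to the sequence of these pairs. The exact and target processes are within $\sqrt{nh}\le n^{-\epsilon/4}$. In the clique model, their densities $f$ and $g$ also satisfy $\int g^2/f\le2$.

\emph{The target process.} Call a run \emph{complete} if $k_n$ flags equal $1$. Split the steps into $\lfloor n/N_0\rfloor$ consecutive blocks of length $N_0$, ignoring any remainder. Each block contains every label. So until the run is complete, each block contains an open step, and produces a flag equal to $1$ with conditional probability at least $\rho$. Since $N_0\le n^{17\epsilon/60}$,
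$$
\rho\lfloor n/N_0\rfloor\ge n^{1/2-4\epsilon/5}\ge\max\{2k_n,n^{1/10}\}.
$$
By the Chernoff bound, the run is complete except with probability $\exp(-n^{1/10}/8)$. The same display shows that each label occurs at least $k_m$ times, so $S$ is well defined in the submatrix model.

Given the flags of a complete run, the entries are independent. They have law $P_1$ on the planted submatrix or clique, and law $P_0$ elsewhere. Step 3 makes the planted sets uniform. Conditioned on completeness, the target process is therefore exactly the planted model. Adding the three errors proves (b).

For (c), the event $E$ has probability at least $\tau/2$ in the target process. By the Cauchy--Schwarz inequality, $g(E)^2\le f(E)\int g^2/f$, so $f(E)\ge\tau^2/8$. Subtracting \eqref{eq:negl} leaves at least $\tau^2/16$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Suppose first that $\A$ is a test. Estimate its acceptance probability on the null model from $n$ independent runs. Do the same on the output of Algorithm~\ref{alg:red}, for each $1\le t\le d'$. By Lemma~\ref{lma:red}, the two probabilities differ by at most $1/n$ if $z_t=0$. They differ by at least $n^{-\epsilon/5}-2n^{-\epsilon/4}$ if $z_t=1$. Declare $z_t=1$ when the estimates differ by more than $n^{-\epsilon/5}/2$. By Hoeffding's inequality, all $d'$ decisions are right with probability $1-o(1)$. They give $s$.

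Suppose next that $\A$ localizes. Run it on the output of Algorithm~\ref{alg:red} with $t=0$, and undo the permutation. If it returns the planted set and that set has size $k_m$, then all returned rows have correct labels. Since $k_m\ge\log n\ge r$, these labels include those of the first $r$ slots. Interpolation modulo $p_1$ then gives $s$.

By Lemma~\ref{lma:red}, this happens with probability at least $n^{-\epsilon/5}/2$ in case (a), and at least $\tau^2/16$ in case (b). Repeat $n$ times in case (a) and $\lceil48/\tau^2\rceil$ times in case (b), and check each candidate by Lemma~\ref{lma:regular}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\gamma=\alpha/2+\delta/4<1/2$ in $\sf CRLWE$. Then \eqref{eq:q} holds. In parts (i) and (ii) we have $I\le1$ and
$$
k_mI\le\log^{1+\alpha}n=d^{(1+\alpha)/2+o(1)}\le d^{1/2+\gamma}/64 ,
$$
so \eqref{eq:cond} holds as well.

Suppose a conclusion of (i) or (ii) fails. Then the hypothesis of Theorem~\ref{thm:red}(a) holds for infinitely many $n$. Given a public key of dimension $d$, run the attack of that theorem for every $n$ with $d(n)=d$, and check the candidates by Lemma~\ref{lma:regular}. All these $n$ are at most $\exp(O(\sqrt d\log d))$. Since $\alpha+\delta<1$, the total time is at most
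\begin{equation}\label{eq:time}
\exp\big(d^{1-\alpha/2-\delta/2+o(1)}\big)\le\exp\big(d^{1-\gamma-\delta/8}\big).
\end{equation}
For infinitely many $d$ the attack succeeds with probability at least $0.9-o(1)$. This contradicts $\sf CRLWE$.

For (iii) it suffices to treat $\alpha=0$. We use the change of measure of \citet{juels2000}. Put $\kappa=\lceil2\log_2n-\log^{1-\delta}n\rceil$, which satisfies \eqref{eq:cond}. By discarding vertices, we may assume that $\A$ outputs a set of size $\kappa$. The expected number of $\kappa$-cliques in $G(n,1/2)$ is
$$
N_\kappa=\binom n\kappa2^{-\binom\kappa2}\le2^{\kappa(\log_2n-(\kappa-1)/2)}\le\exp\big(O(\log^{2-\delta}n)\big).
$$
Let $\PP_0$ be the law of $G(n,1/2)$. Under $\mathcal G(n,\kappa)$, a graph $\Gamma$ with planted set $R$ has probability $\PP_0(\Gamma)/N_\kappa$ if $R$ is a clique of $\Gamma$, and $0$ otherwise. Summing over $(\Gamma,R)$ gives
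$$
\PP_{\mathcal G(n,\kappa)}(\A\text{ outputs }R)=\frac{\PP_0(\A\text{ outputs a $\kappa$-clique})}{N_\kappa}.
$$
If the numerator does not tend to $0$, then for infinitely many $n$ Theorem~\ref{thm:red}(b) applies with $\tau=\exp(-O(\log^{2-\delta}n))\ge2^{-d^2}$. The resulting attack again obeys \eqref{eq:time}, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
In both models $k_mI\le K^2\log n$. The maximality of $d(n)$ gives $\epsilon\log n\le120\sqrt d\log(4d)\le121\sqrt d\log d$. So \eqref{eq:q} and \eqref{eq:cond} hold with $A=64\cdot121K^2/\epsilon$. When $\A$ runs in polynomial time, the attack in the previous proof takes time $\exp(O(\sqrt d\log d))$. This is below $\exp(d^{1/2+\delta'})$.
\end{proof}

\appendix
\section{Encrypted Evaluation}\label{app}

We prove Lemma~\ref{lma:eval} in full, since we need it for a general modulus and with a very small error. Steps 1 and 2 are the bootstrapping of \citet{gentry2009}, carried out with branching programs as in \citet{bv2014} and \citet{tfhe2020}. Step 3 is the argument of \citet{ducas2016}. Step 4 uses the modulus switching of \citet{bv2011}. The proof is short because we may spend time polynomial in $q$.

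\begin{proof}[Proof of Lemma~\ref{lma:eval}]
For a pair $c=(a,b)\in\RR_q^2$, define its \emph{phase} $\ph(c)=b-as$. The phase is $\RR$-linear in $c$, and the phase of a sample has norm at most $d^2$. For $w\in\Z_q$, let $\bit(w)$ be $1$ if $|w|>q/4$ and $0$ otherwise. Let $\bit(c)$ be the bit of the constant coefficient of $\ph(c)$.

Binary expansion gives a row vector $\mathrm{bin}(c)\in\RR^{2\ell}$, with all coefficients in $\{0,1\}$, such that $\mathrm{bin}(c)\,G=c$. Therefore
\begin{equation}\label{eq:mux}
\mathrm{bin}(c)\,K_t=z_tc+\mathrm{bin}(c)\,Z_t,\qquad\|\ph(\mathrm{bin}(c)\,Z_t)\|\le2\ell d^3 .
\end{equation}

\emph{Step 1: look-ups.} Let pairs $c,c'$ and a function $\psi:\{0,1\}^2\to\RR_q$ be given. We compute, deterministically and in time $\poly(q)$, a pair $c''$ with
\begin{equation}\label{eq:lookup}
\big\|\ph(c'')-\psi(\bit(c),\bit(c'))\big\|\le d^5 .
\end{equation}
The secret is an affine function of $z$. So the constant coefficients of $\ph(c)$ and $\ph(c')$ form a vector $w_0+\sum_{t=1}^{d'}z_tw_t$, with known $w_0,\dots,w_{d'}\in\Z_q^2$. For every $w\in\Z_q^2$ put $c_{d'}(w)=(0,\psi(\bit(w)))$, with $\bit$ applied to each coordinate. For $t=d',\dots,1$ put
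$$
c_{t-1}(w)=c_t(w)+\mathrm{bin}\big(c_t(w+w_t)-c_t(w)\big)\,K_t .
$$
By \eqref{eq:mux}, the phases of $c_{t-1}(w)$ and $c_t(w+z_tw_t)$ differ by at most $2\ell d^3$ in norm. Since $2\ell d^3d'\le d^5$, the pair $c''=c_0(w_0)$ satisfies \eqref{eq:lookup}.

\emph{Step 2: circuits.} By \eqref{eq:mux}, the pair $\mathrm{bin}((0,\lfloor q/2\rfloor))\,K_t$ has bit $z_t$. A two-input gate is evaluated by Step 1, with $\psi$ equal to $\lfloor q/2\rfloor$ times the gate. In this way we obtain, for each wire of any circuit on input $z$, a pair whose bit is the value of that wire.

Lift $\mu=F(z)$ to $\RR'$ with coefficients in $[0,Q)$. Extend $F$ so that it outputs the binary digits of the coefficients of $\lfloor q\mu/Q\rceil$, and evaluate this circuit. There are $r\ell\le2d$ output digits.

\emph{Step 3: forgetting the circuit.} To \emph{wash} a pair $c$ with bit $\beta$, first apply Step 1 to get $c''$ with $\|\ph(c'')-\beta\lfloor q/2\rfloor\|\le d^5$. Then add to $c''$ the sum of a uniformly random subset of the public samples $(a_i,b_i)$. Finally add $(0,u)$, where $u$ is uniform on $\{u\in\RR:\|u\|\le d^7\}$.

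The new phase is $\beta\lfloor q/2\rfloor+e'+u$, where $e'$ depends on $c$ and the subset, and $\|e'\|\le2d^5$. So washing preserves the bit. Given the subset, the law of $e'+u$ is within $d\cdot2d^5/(2d^7+1)\le1/d$ of the law of $u$. By regularity, the first coordinate of the washed pair is within $1/8$ of uniform. A pair is determined by its first coordinate and its phase. Hence the washed pair is within $1/8+1/d\le1/4$ of a law that depends only on $\beta$.

Washing is thus a Markov chain on the pairs with bit $\beta$, and any two of its transition laws are within $1/2$. Each step contracts total variation by a factor $1/2$. Let $\mathcal W_\beta$ be the law after $4d^2$ washes started from $(0,\beta\lfloor q/2\rfloor)$. Wash each output pair of Step 2 independently, $4d^2$ times. The joint law of the results is within $2d\cdot2^{-4d^2}\le2^{-3d^2}$ of the product of the corresponding laws $\mathcal W_\beta$. This product depends on $F$ only through $\mu$.

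The remaining step does not use $F$. We define $\mathcal E_\mu$ as its output when it is applied to this product law. This gives (b).

\emph{Step 4: packing.} Suppose a washed pair holds the digit $\beta$ of weight $2^i$ in the coefficient of $\omega^{i'}$. Apply Step 1 to it, so that the new phase is within $d^5$ of $\beta\,2^i\omega^{i'}$ in norm. Add the results over all digits, and lift the sum to $(a,b)\in\RR^2$. Then
$$
b-as\in\frac qQ\,\mu+e_1+q\RR,\qquad\|e_1\|\le2d^6+\tfrac12\le d^7,
$$
where $e_1$ has rational coefficients. Put $a'=\lfloor Qa/q\rceil$ and $b'=\lfloor Qb/q\rceil$. Since $Q\le q$ and $\|s\|\le d^2$,
$$
b'-a's\equiv\mu+e_2\pmod Q,\qquad e_2\in\RR,\qquad\|e_2\|\le d^7+\tfrac12+\tfrac12d^3\le d^8 .
$$

Let $\pi:\RR=\bigoplus_{i<r}\xi^i\RR'\to\RR'$ be the projection on the summand $i=0$. It is $\RR'$-linear, so $\pi(a's)=\sum_i\pi(a'\xi^i)s_i$. Draw $e_3$ uniformly from $\{e\in\RR':\|e\|\le d^8\}$, and output
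$$
h_i=\pi(a'\xi^i),\qquad y=\pi(b')+e_3\pmod Q .
$$
Then $y=\sum_ih_is_i+\mu+e$ with $e=\pi(e_2)+e_3$, and $\|e\|\le2d^8$. Exactly one of the $(2d^8+1)^r$ values of $e_3$ makes $e=0$. This proves (a).
\end{proof}

\end{document}
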